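\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\id}{\mathrm{id}}

\title[Ax--Schanuel for linearizers]{An Ax--Schanuel theorem for the linearizers\\ of rational maps of $\mathbb{P}^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

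\begin{document}

\maketitle

\section*{Introduction}

In \cite{Cas}, G.~Casale determines the Galois envelope, in the sense of Malgrange \cite{Mal}, of a rational map $R$ of degree $d\geq2$. No differential equation constrains it, unless $R$ is conjugate to $z^{\pm d}$, to a Chebyshev polynomial up to sign, or to a Latt\`es map. Following him, we call these three families \emph{integrable}. The idea behind this word is that a large envelope should force the dynamics to be very transcendental. The last remark of \cite{Cas} asks how this is reflected in the \emph{linearizers} of $R$, also called Poincar\'e functions. These are the meromorphic functions $\Psi:\CC\to\PP^1$, injective near $0$, such that
\[
\Psi(\lambda x)=R(\Psi(x))\qquad\text{for some }|\lambda|>1 .
\]

The linearizers of integrable maps are built from exponential and elliptic functions, and their functional transcendence is governed by the theorem of Ax \cite{Ax1,Ax2}. We prove the corresponding theorem, with derivatives of all orders, for all the other rational maps.

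Fix linearizers $\Psi_1,\dots,\Psi_n$ of non-integrable maps $R_1,\dots,R_n$, with multipliers $\lambda_i$ and degrees $d_i\geq 2$. Repetitions are allowed. Let $x_1,\dots,x_n$ be non-constant holomorphic functions on a connected complex manifold, and let $\rk(x)$ be the generic rank of $(x_1,\dots,x_n)$. A pair $i\neq j$ is \emph{special} if $x_i,x_j$ are algebraically dependent over $\CC$ and so are $\Psi_i(x_i),\Psi_j(x_j)$.

\begin{maintheorem}
If no pair is special, then for every $k\geq0$
\[
\trdeg_\CC\ \CC\bigl(x_i,\ \Psi_i(x_i),\ \Psi_i'(x_i),\dots,\Psi_i^{(k)}(x_i)\ ;\ 1\leq i\leq n\bigr)\ \geq\ n(k+1)+\rk(x).
\]
\end{maintheorem}

The hypothesis is necessary, since a special pair makes the inequality fail for large $k$. It is also explicit (Proposition~\ref{special}). For a special pair, $x_j$ is a constant times a positive rational power of $x_i$, and $(\Psi_i(x_i),\Psi_j(x_j))$ lies on a curve invariant under some $(R_i^{\circ a},R_j^{\circ b})$. When $\Psi_i=\Psi_j$, the ratio $x_j/x_i$ is a constant, which belongs to a fixed group containing $\lambda_i^\ZZ$ with finite index.

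\begin{corollary}
Let all the rational maps involved be non-integrable.
\begin{enumerate}
\item[(a)] If the $x_i$ are algebraic functions of $t$ and no pair is special, the functions $\Psi_i(x_i(t))$ and all their derivatives are algebraically independent over $\CC(t)$. In particular a linearizer satisfies no algebraic differential-difference equation for $t\mapsto t+1$, for $t\mapsto t^p$ with $p\geq2$, or for $t\mapsto qt$ when no positive power of $q\in\CC^*$ lies in $\lambda^\ZZ$.
\item[(b)] Distinct branches of $\Psi^{-1}(y)$ on a disc, together with all their derivatives, are algebraically independent over $\CC(y)$.
\item[(c)] A local conjugacy between two maps at repelling fixed points is either algebraic or differentially transcendental.
\end{enumerate}
\end{corollary}

The first two sections collect what we need about dynamics and about jets. The third describes special pairs, and the fourth contains the proof.

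The case $n=1$ is Ritt's theorem that $\Psi$ is differentially transcendental \cite{Ritt}; see also \cite{BB,DVF}. Pakovich \cite{Pak1} describes the algebraic relations, without derivatives, between two linearizers evaluated at powers of one variable. Relations of order zero that are invariant under the dynamics fall under the theory of invariant subvarieties \cite{MS}, which Nguyen \cite{Ngu} applied to B\"ottcher coordinates. To our knowledge no statement was available for arbitrary arguments $x_i$, even algebraic ones. Our inequality is the one satisfied by Zilber's generic function \cite{Zil} and by Liouville series \cite{Wil}.

The Ax--Schanuel theorems of \cite{Ax1,PT,MPT,BCFN} rest on a differential equation and on a Lie group containing the deck transformations. Neither exists here. In their place we use the affine charts that Lyubich and Minsky \cite{LM} attach to backward orbits. By Nevanlinna theory, the translations of a random chart provide a vector field tangent to the variety of algebraic relations. By Casale's theorem, a random chart is differentially transcendental. These two facts are incompatible if there are too many relations.

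\section{Some reminders on holomorphic dynamics}

Let $R$ be a rational map of degree $d\geq2$, with Julia set $\J_R$ and equilibrium measure $\mu$. This measure has no atom, its support is $\J_R$, and $R^*\mu=d\mu$. It is the limit of $d^{-N}(R^{\circ N})^*\nu$ when $\nu$ is a smooth probability measure, or the Dirac mass at a point with infinite backward orbit \cite{Lyu}.

A linearizer $\Psi$ is transcendental, as one sees by comparing degrees. Since $R$ is Lipschitz for the spherical metric, the functional equation bounds the spherical derivative of $\Psi$ by $C(1+|x|)^A$ for some $A,C>0$. Hence $|\Psi|\leq2(1+|\Psi(x)|)$ on a disc centred at $x$ of radius comparable to $(1+|x|)^{-A}(1+|\Psi(x)|)^{-1}$. Cauchy's inequalities give
\begin{equation}\label{cauchy}
|\Psi^{(j)}(x)|\leq C_j\,(1+|\Psi(x)|)^{j+1}(1+|x|)^{jA}.
\end{equation}

We use two classical properties of non-integrable maps. Let $\nu_\ell(q)$ be the least common multiple of the local degrees of $R^{\circ\ell}$ at the preimages of $q$. The first property expresses that the orbifold of $R$ is not parabolic.

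\begin{theorem}[\cite{DH,Mil}]\label{orbifold}
If $R$ is not integrable, then $\sum_{q\in\PP^1}(1-1/\nu_\ell(q))>2$ for some $\ell$.
\end{theorem}

\begin{theorem}[Levin \cite{Lev}]\label{levin}
Let $R$ be non-integrable and let $\Delta$ be a disc meeting $\J_R$. Let $\sigma_N:\Delta\to\PP^1$ be holomorphic maps such that each $\sigma_N^*\mu$ is a positive multiple of $\mu|_\Delta$. If $\sigma_N$ converges locally uniformly to a non-constant map, the sequence is eventually constant.
\end{theorem}

The condition on $\mu$ holds in particular when $R^{\circ M}\circ\sigma_N=R^{\circ M}$ for some $M=M(N)$.

We now construct the charts. Let $E_\ell$ be the union of the images of $\mathrm{Crit}(R)\cup\{\infty\}$ under $\id,R,\dots,R^{\circ\ell}$, and let $E$ be the countable set $\bigcup_\ell E_\ell$. For $y^0\notin E$, let $\B(y^0)$ be the set of sequences $b=(g_N)_{N\geq0}$ of germs at $y^0$ with $g_0=\id$ and $R\circ g_{N+1}=g_N$. It carries the probability measure for which each value of $g_N$ has mass $d^{-N}$. The next lemma is essentially contained in \cite{Lyu,LM}.

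\begin{lemma}\label{charts}
For almost every $b\in\B(y^0)$, all the $g_N$ extend to univalent functions $\Delta\to\CC$ on a common disc $\Delta$ centred at $y^0$, and:
\begin{enumerate}
\item[(i)] $\varphi_N=(g_N-g_N(y^0))/g_N'(y^0)$ converges locally uniformly on $\Delta$ to a univalent function $\varphi_b$;
\item[(ii)] every $g_N\circ\varphi_b^{-1}$ extends to a meromorphic function on $\CC$;
\item[(iii)] $\log|g_N'(y^0)|=O(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega\ni y^0$ be a simply connected domain disjoint from $E_\ell$. All inverse branches of order $\ell$ are defined on $\Omega$, with values in $\CC$. Distinct branches of the same order have disjoint images. So at most $2d-1$ of them meet $R(\mathrm{Crit}(R)\cup\{\infty\})$, and each of the others has $d$ continuations with values in $\CC$. Therefore
\begin{equation}\label{loss}
\text{all $b$ outside a set of measure $O(d^{-\ell})$ extend to $\Omega$,}
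\end{equation}
with a constant depending only on $d$. Thus almost every $b$ extends to some disc $\Delta$. For fixed $\Delta$, the spherical area of $g_N(\Delta)$ has integral $O(d^{-N})$ over these $b$, so it tends to $0$ almost surely.

Given $\varepsilon>0$, choose $\ell$ so that the measure in \eqref{loss} is less than $\varepsilon$. Since $\mu$ has no atom, there is $r>0$ such that for large $N$, with probability at least $1-\varepsilon$, we have $|g_N(y^0)|\leq1/r$ and the disc of radius $r$ about $g_N(y^0)$ avoids $E_\ell$. With conditional probability at least $1-\varepsilon$, the rest of the sequence then extends to this disc. So with probability at least $1-2\varepsilon$ both events occur for infinitely many $N$. As $\varepsilon$ is arbitrary, this holds for almost every $b$, with $r$ depending on $b$.

Along these $N$ we have $g_N'(y^0)\to0$, by Koebe's theorem and the area bound. For all $N'>N$ we have $\varphi_{N'}=H_{N,N'}\circ\varphi_N$, where $H_{N,N'}$ is univalent on the disc of radius $r_N=r/|g_N'(y^0)|$ and tangent to the identity at $0$. Since $r_N\to\infty$, Koebe's theorem shows that $(\varphi_{N'})$ is a Cauchy sequence. This is (i). In the limit $\varphi_b=H_N\circ\varphi_N$, where $H_N^{-1}$ is defined on the disc of radius $r_N/4$. For $m\leq N$,
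\[
g_m\circ\varphi_b^{-1}=R^{\circ(N-m)}\bigl(g_N(y^0)+g_N'(y^0)H_N^{-1}\bigr),
\]
which gives (ii).

Finally let $L$ be a Lipschitz constant of $R$. Then $|g_N'(y^0)|\geq cL^{-N}$. Moreover $g_N(\Delta)$ omits $\infty$ and contains the spherical $cL^{-N}$-neighbourhood of $g_N(\frac12\Delta)$. So $|g_N|\leq CL^N$ on $\frac12\Delta$, and (iii) follows.
\end{proof}

We call $\varphi_b$ the \emph{chart} of $b$. If $b$ extends to a domain $\Omega$, so does $\varphi_b$, by the theorems of Koebe and Vitali. Moving the base point within $\Omega$ composes $\varphi_b$ with an affine map. If $b'\in\B(g_1(y^0))$ is the tail of $b$, then $\varphi_b$ and $\varphi_{b'}\circ g_1$ also differ by an affine map.

\section{Jets and the Galois envelope}

\subsection{Contact forms}

A \emph{configuration} is a tuple $(x_1,\dots,x_n)$ of non-constant holomorphic functions on a connected manifold $U$. We put
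\[
y_{i,j}=\Psi_i^{(j)}(x_i),\qquad y_i=y_{i,0},\qquad K_k=\CC(x_i,y_{i,j}\ ;\ j\leq k),\qquad F=\bigcup_kK_k .
\]
The ring $\A=\CC[X_i,Y_{i,j}]$ of functions on jets has the total derivations
\[
D_i=\frac{\partial}{\partial X_i}+\sum_jY_{i,j+1}\frac{\partial}{\partial Y_{i,j}} .
\]
Let $\p\subset\A$ be the prime ideal of relations between the $x_i$ and the $y_{i,j}$. It defines in the space $\CC^{n(k+2)}$ of $k$-jets an irreducible variety $W_k$ with function field $K_k$.

We write $\Omega_F$ for the space of K\"ahler differentials of $F$ over $\CC$. Recall that $F\otimes\Omega_K$ embeds in $\Omega_F$ for every subfield $K\supset\CC$, and has dimension $\trdeg_\CC K$. A derivation $D$ acts on differentials by the Lie derivative $L_D(a\,db)=Da\,db+a\,d(Db)$.\begin{definition}
The configuration is \emph{free} if the forms $\theta_{i,j}=dy_{i,j}-y_{i,j+1}dx_i$, for $1\leq i\leq n$ and $j\geq0$, are linearly independent in $\Omega_F$.
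\end{definition}

Passing to these forms is the method of \cite{Ax1}.

\begin{lemma}\label{free}
A free configuration satisfies the inequality of the main theorem. If a configuration is not free, then $\operatorname{codim}W_k\to\infty$. In particular, a configuration is free if and only if $\operatorname{codim}W_k$ is bounded.
\end{lemma}

\begin{proof}
The $\theta_{i,j}$ with $j\leq k$ lie in $F\otimes\Omega_{K_k}$. They vanish as meromorphic forms on $U$, whereas the $dx_i$ have rank $\rk(x)$ there. This gives the first assertion.

For the second, shrink $U$ to a ball, with field of meromorphic functions $\M$. Choose a vector field $D$ with $Dx_i\neq0$ for all $i$. In $\Omega_\M$ we have
\begin{equation}\label{lie}
L_D\theta_{i,j}=(Dx_i)\,\theta_{i,j+1}.
\end{equation}
The successive Lie derivatives of a non-trivial relation between the $\theta_{i,j}$ therefore have increasing orders. They give infinitely many independent linear relations between the $dx_i$ and the $dy_{i,j}$.
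\end{proof}

\subsection{The envelope and the charts}

A \emph{differential invariant} of $R$ is a rational function $I$ of the jet at $0$ of an invertible germ $u:(\CC,0)\to\PP^1$, such that $I(R\circ u)=I(u)$. The local transformations preserving $I$ are the solutions of a Lie $\mathcal D$-groupoid \cite{Mal}, whose ideal is non-zero if $I$ is not constant. The main theorem of \cite{Cas} thus contains the following statement.

\begin{theorem}[Casale]\label{casale}
Every differential invariant of a non-integrable map is constant.
\end{theorem}

We strengthen it by a maximal mass argument in the manner of Furstenberg \cite{Fur}.

\begin{proposition}\label{hyper}
If $R$ is not integrable and $y^0\notin E$, then $\varphi_b$ is differentially transcendental over $\CC(y)$ for almost every $b\in\B(y^0)$.
\end{proposition}

\begin{proof}
Put $a_b=\varphi_b''/\varphi_b'$. It does not change when $\varphi_b$ is composed with an affine map. A change of variable $u$ acts by $u^*a=(a\circ u)u'+u''/u'$, which induces a triangular affine transformation of $(a,a',\dots,a^{(r)})$.

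Let $y\notin E$, and let $\Pi$ be a differential polynomial whose coefficients lie in the algebraically closed field of germs at $y$ of (possibly ramified) algebraic functions. Let $m_y(\Pi)$ be the measure of $\{b\in\B(y):\Pi(a_b)=0\}$. This number is invariant under analytic continuation of the coefficients. Indeed, two nearby points outside $E$ lie in a small simply connected domain avoiding $E_\ell$, and we let $\ell\to\infty$ in \eqref{loss}. Moreover
\begin{equation}\label{mean}
m_y(\Pi)=\frac1d\sum_g m_{g(y)}(g_*\Pi),
\end{equation}
where $g$ runs over the inverse branches of $R$ at $y$, and $g_*\Pi$ is the equation transported by $g$. This transport preserves order and irreducibility.

Suppose the proposition false. A differentially algebraic function satisfies an equation with coefficients in $\QQ$, and there are countably many of these. So $m_y(\Pi)>0$ for some $y$ and some $\Pi\neq0$. Let $r$ be the smallest order for which this happens.

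Two non-proportional irreducible polynomials of order $r$ have a non-zero resultant of smaller order (or no common solution, if $r=0$). The corresponding subsets of $\B(y)$ are therefore disjoint up to a null set. So among irreducible polynomials of order $r$, taken up to a factor, the maximum of $m_y$ is attained on a finite non-empty set $S_y$. The maximum is independent of $y$, and analytic continuation carries the sets $S_y$ onto one another. Hence the product $\Pi_0$ of the elements of $S_y$ can be normalized to have coefficients in $\CC(y)$. By \eqref{mean}, $g_*S_y=S_{g(y)}$ for every $g$. Thus $R$ preserves the equation $\Pi_0=0$.

To an invertible germ $u$ associate the pull-back of $\Pi_0$ by $u$, evaluated at $0$, as a point of a projective space of polynomials in $a,\dots,a^{(r)}$. This depends rationally on the $(r+2)$-jet of $u$ and is invariant under $R$. It is not constant, because the changes of variable fixing $0$ act transitively on the $r$-jets of $a$ and so preserve no hypersurface. This contradicts Theorem~\ref{casale}.
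\end{proof}

To handle several charts at once we use a form of Abel's elimination method for functional equations.

\begin{lemma}\label{abel}
Let $y_i$, $i\in I$, be finitely many non-constant, pairwise algebraically independent rational functions on an irreducible variety $W$, regular at a smooth point $w$. Let $v_i$ be a differentially transcendental germ at $y_i(w)$. Then the germs $v_i^{(j)}(y_i)$, for $i\in I$ and $j\geq0$, are algebraically independent over $K=\CC(W)$.
\end{lemma}

\begin{proof}
For a single $i$, restrict a relation to a general algebraic curve passing near $w$: this gives a differential equation for $v_i$.

Let $K'$ be the field generated over $K$ by all these germs. By the preceding case, the forms $\eta_{i,j}=d(v_i^{(j)}(y_i))$, $j\geq0$, are a basis of a subspace $M_i$ of $\Omega_{K'/K}$. We must show that the sum of the $M_i$ is direct. A rational vector field $\delta$ on $W$ preserves $K$ and $K'$, and $L_\delta\eta_{i,j}=(\delta y_i)\,\eta_{i,j+1}$.

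Take a relation $\sum m_i=0$, $m_i\in M_i$, with as few non-zero terms as possible, say $m_1,m_2\neq0$. Choose $\delta$ with $\delta y_2=0$ and $\delta y_1\neq0$. The $L_\delta^sm_2$ span a finite-dimensional space, so some monic polynomial in $L_\delta$ kills $m_2$. It preserves every $M_i$ and does not kill $m_1$. This gives a shorter relation, a contradiction.
\end{proof}

\section{The special pairs}

In this section $n=2$. We first give the form of special pairs, and then a criterion for recognizing them.

\begin{proposition}\label{special}
If the pair is special, then $x_2^q=c\,x_1^p$ for some $c\in\CC^*$ and coprime $p,q\geq1$. The irreducible algebraic curve $C$ containing $(y_1,y_2)$ is invariant under $(R_1^{\circ a},R_2^{\circ b})$ for some $a,b\geq1$.

If moreover $\Psi_1=\Psi_2=\Psi$, then $x_2/x_1$ is a constant belonging to the group $\Gamma$ of those $c\in\CC^*$ for which $\Psi(cx)$ is algebraic over $\CC(\Psi(x))$. This group contains $\lambda_1^\ZZ$ with finite index.
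\end{proposition}

\begin{proof}
Expand the algebraic function $x_2=\chi(x_1)$ at infinity:
\[
\chi(x)=c_0x^\alpha(1+c'x^{-\beta}+\cdots),\qquad \alpha,\beta\in\QQ,\quad\beta>0 .
\]
Here $c'\neq0$ unless $\chi$ is a monomial, in which case we set $c'=0$ and $\beta=1$. We have $\alpha>0$. Otherwise $\Psi_2\circ\chi$ would have a limit at infinity, and $\Psi_1$ would have finitely many cluster values there.

Let $e$ be the degree of the first projection of $C$. Choose a disc $\Delta$ meeting $\J_{R_1}$ on which $\Psi_1$ has $e+1$ distinct inverse branches, with images relatively compact in a plane slit along a ray from $0$. Fix $\log x$ on this slit plane, and fix $\log\lambda_1$. Choose $M=M(N)$ so that the leading coefficient of
\[
\chi_N(x)=\lambda_2^{-M}\chi(\lambda_1^Nx)
\]
has modulus in $[1,|\lambda_2|)$. Along a subsequence, $\chi_N$ converges to a monomial $\chi_\infty$. We claim that $\chi_N=\chi_\infty$ for infinitely many $N$.

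For each of the $e+1$ branches $\iota$, the point $(R_1^{\circ N}(y),\,R_2^{\circ M}\Psi_2\chi_N\iota(y))$ lies on $C$. So two of the branches, $\iota$ and $\iota'$, give the same function of $y$. After extraction they do not depend on $N$. The map $\gamma=\iota'\circ\iota^{-1}$ satisfies
\[
\gamma\neq\id,\qquad\Psi_1\gamma=\Psi_1,\qquad R_2^{\circ M}\Psi_2\chi_N\gamma=R_2^{\circ M}\Psi_2\chi_N .
\]
Take $x^0\in\iota(\Delta\cap\J_{R_1})$ such that $\Psi_2\chi_\infty$ is locally invertible at $x^0$ and at $\gamma(x^0)$. Then $\Psi_2\chi_\infty(x^0)\in\J_{R_2}$. Otherwise the maps $R_2^{\circ M}\Psi_2\chi_N$ would be equicontinuous at $x^0$. The projections of $C$ being finite, so would be the maps $R_1^{\circ N}\Psi_1$, which is false.

Theorem~\ref{levin} now applies to the maps $(\Psi_2\chi_N)\gamma(\Psi_2\chi_N)^{-1}$. It shows that $\varepsilon_N=\chi_\infty^{-1}\chi_N$ commutes with $\gamma$ for large $N$. We have
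\[
\varepsilon_N(x)-x=s_Nx+t_Nx^{1-\beta}+o(t_N),\qquad s_N,t_N\to0 .
\]
If the claim is false, divide by $|s_N|+|t_N|$ and pass to a limit. We find that $\gamma$ preserves a non-zero vector field $(sx+tx^{1-\beta})\partial_x$. This field is affine in the coordinate $x^\beta$, and hence so is $\gamma$. Thus $\gamma$ continues to infinity, where $\gamma(x)\sim\kappa x$ with $\kappa\neq0$. The maps $\gamma_N(x)=\lambda_1^{-N}\gamma(\lambda_1^Nx)$ converge to $\kappa x$ and satisfy $R_1^{\circ N}\Psi_1\gamma_N=R_1^{\circ N}\Psi_1$. Theorem~\ref{levin}, applied to $\Psi_1\gamma_N\Psi_1^{-1}$, gives $\gamma(x)=\kappa x$. Since $\Psi_1$ is injective near $0$, we get $\gamma=\id$. This contradiction proves the claim.

So $\chi$ is a monomial. An equality $\chi_N=\chi_{N'}$ says that its graph is invariant under some $(\lambda_1^a,\lambda_2^b)$ with $a,b\geq1$. Then $C$ is invariant under $(R_1^{\circ a},R_2^{\circ b})$, and the induced map of $C$ has degree $d_1^a=d_2^b$.

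If $\Psi_1=\Psi_2$, we may take $R_1=R_2=R$ and $\lambda_1=\lambda_2$. Then $a=b$, so $\alpha=1$. For $c\in\Gamma$ the corresponding curve is invariant under $(R,R)$. On its normalization, the two pull-backs of the spherical area form are proportional up to $dd^c$ of a smooth function. Iterating, we see that the two pull-backs of $\mu$ are proportional. Theorem~\ref{levin}, applied to $\Psi(c\,\Psi^{-1})$ near $\Psi(0)$, shows that $\Gamma$ is discrete. Hence $\Gamma/\lambda_1^\ZZ$ is finite.
\end{proof}

Put $z_{i,N}=\Psi_i(\lambda_i^{-N}x_i)$, so that $z_{i,0}=y_i$ and $R_i(z_{i,N+1})=z_{i,N}$. The use of the Riemann--Hurwitz formula in the next proof follows Pakovich \cite{Pak2}.

\begin{proposition}\label{genus}
Suppose that $y_1,y_2$ are algebraically dependent, and that the field $\CC(z_{1,N},z_{2,M})$ has genus at most $1$ for all $N,M$. Then the pair is special.
\end{proposition}

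\begin{proof}
Fix $M$. Let $C_N$ be the smooth projective curve of $\CC(z_{1,N},z_{2,M})$, and $h_N:C_N\to\PP^1$ the map $z_{1,N}$. The degree of $h_N$ is non-increasing, so it equals some $\delta$ for all large $N$. We bound $\delta$ independently of $M$.

Take $\ell$ as in Theorem~\ref{orbifold} for $R_1$, and let $V$ be the set of critical values of $R_1^{\circ\ell}$. For large $N$, the curve $C_{N+\ell}$ is the normalization of the whole fibre product of $h_N$ and $R_1^{\circ\ell}$. The map $C_{N+\ell}\to C_N$ has degree $d_1^\ell$, hence at most $2d_1^\ell$ critical values. At any other point of $C_N$, lying above $q$, the local degree of $h_N$ is a multiple of $\nu_\ell(q)$. So
\[
\#h_N^{-1}(V)\leq2d_1^\ell+\delta\sum_{q\in V}1/\nu_\ell(q).
\]
The Riemann--Hurwitz formula for $h_N$ gives $\delta\,\#V-\#h_N^{-1}(V)\leq2\delta$. Therefore
\[
\delta\Bigl(\sum_q\bigl(1-1/\nu_\ell(q)\bigr)-2\Bigr)\leq2d_1^\ell,
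\]
and $\delta\leq\delta_1$ for a constant $\delta_1$ depending only on $R_1$.

The relation between $y_1$ and $y_2$ places $(x_1,x_2)$ on a closed irreducible analytic curve $Z\subset\CC^2$. On $Z$, every $z_{2,M}$ satisfies a monic equation of degree at most $\delta_1$ whose coefficients are meromorphic functions of $x_1$. So above each $x_1$ outside a countable set, every $z_{2,M}$ takes at most $\delta_1$ values. As $\Psi_2$ is injective near $0$, such a fibre has at most $\delta_1$ points. The same argument applies to the other projection. The area of $Z$ in the ball of radius $\tau$ is then $O(\tau^2)$, and $Z$ is algebraic by Stoll's theorem \cite{Sto}.
\end{proof}

\section{Proof of the main theorem}

By Lemma~\ref{free}, it suffices to prove that a configuration without special pair is free. Suppose that there is a counterexample, and take one with $n$ minimal.

\begin{lemma}\label{curve}
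We may assume that $U$ is the normalization of a closed irreducible analytic curve in $\CC^n$. We may also assume that the functions $\rho_i=dx_i/dx_1$ belong to $F$, and that $(\rho_i)$ spans the space of solutions $e\in F^n$ of
\begin{equation}\label{system}
\sum_ie_i\,D_iP=0\quad\text{in }F,\qquad P\in\p .
\end{equation}
\end{lemma}

\begin{proof}
Substituting $\Psi_i^{(j)}(X_i)$ for $Y_{i,j}$ turns the elements of $\p$ into meromorphic functions on $\CC^n$. Clearing denominators, we see that the closure $V(\p)$ of their common zero set outside the poles is analytic. Let $Z$ be an irreducible component of $V(\p)$ containing the image of the configuration. Its ideal of relations is again $\p$. So its regular part is a counterexample.

Consider those of the forms $dx_i$ and $dx_j/x_j-\alpha\,dx_i/x_i$, $\alpha\in\QQ$, which do not vanish identically on $Z$. At a very general point of $Z$, choose a tangent vector killed by none of them. Cut $Z$ transversally at this point by an affine subspace of codimension $\dim Z-1$ containing the vector. Let $U$ be the normalization of the component of the intersection through this point.

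The $x_i$ are non-constant on $U$. The ideal of $U$ contains $\p$, so $U$ is not free, by Lemma~\ref{free}. If a pair were special on $U$, then $x_j^q/x_i^p$ would be constant on $U$ by Proposition~\ref{special}. It would be constant on $Z$ by the choice of the vector, and the pair would be special on $Z$. So $U$ is a counterexample. From now on $\p$ is its ideal. It contains the equations of the affine subspace, so $U$ is a component of $V(\p)$.

The vector $(\rho_i)$ is a meromorphic solution of \eqref{system}, so it remains to exclude two independent solutions in $F^n$. After clearing denominators, these would give two derivations $\sum e_iD_i$ of $\A$ preserving $\p$. Near a general point of $U$ they define two independent vector fields on $\CC^n$ preserving the analytic ideal generated by $\p$. Both are then tangent to the curve $U$, which is absurd.
\end{proof}

Thus $D=d/dx_1=\sum\rho_iD_i$ is a derivation of $F$. For large $k$, the extension $K_{k+1}/K_k$ is purely transcendental. Indeed, assume $\rho_i\in K_{k-1}$, and let $(y_{i,k})_{i\in B}$ be a transcendence basis of $K_k/K_{k-1}$. Differentiating minimal polynomials gives $K_{k+1}=K_k(y_{i,k+1};\,i\in B)$. So the relative transcendence degrees are non-increasing, and once they are constant these generators are independent. We only consider such large $k$ below.

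Choose $t_0\in U$ outside a countable set, so that the following holds. Its image $w_k$ in each $W_k$ is a smooth point, the projections $W_{k+1}\to W_k$ are submersions at these points, $dy_i\neq0$ at $t_0$, and $y_i^0=y_i(t_0)$ lies outside the set $E$ of $R_i$. Let $F'\supset F$ be the union over $k$ of the fields of meromorphic germs on $(W_k,w_k)$. Note that these are germs on $W_k$, not merely on $U$.

Let $\Sigma$ be the set of $F$-embeddings into $F'$ of the algebraic extension of $F$ generated by all the $z_{i,N}=\Psi_i(\lambda_i^{-N}x_i)$. The field
\[
K_k^N=K_k(z_{1,N},\dots,z_{n,N})
\]
has a degree $m_N$ over $K_k$ which does not depend on $k$, and it has $m_N$ embeddings into $F'$ over $K_k$. So $\Sigma$ is a projective limit of finite sets, and it carries the limit of the uniform probability measures.

An element $\sigma\in\Sigma$ sends $z_{i,N}$ to $g_{i,N}(y_i)$, where $b_i=(g_{i,N})_N\in\B(y_i^0)$. The law of $b_i$ is bounded by a multiple of the measure of $\B(y_i^0)$. Indeed $[K_k(z_{i,N}):K_k]\geq d_i^N/C$, where $C$ is the degree over $\CC(y_i)$ of its algebraic closure in $K_k$. So for almost every $\sigma$, Lemma~\ref{charts} and Proposition~\ref{hyper} apply to all the $b_i$.

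For such $\sigma$, write $\varphi_i$ for the chart of $b_i$, viewed as a function of $Y_{i,0}$. Put
\[
v_i=1/\varphi_i',\qquad q_{i,j}=D_i^j\bigl(v_i(Y_{i,0})\bigr),\qquad\xi_i=\sum_jq_{i,j}\frac{\partial}{\partial Y_{i,j}} .
\]
The field $\xi_i$ is the prolongation to jets of the infinitesimal translation of the chart. It commutes with $D_i$. In the local coordinates $(X_i,\varphi_i,D_i\varphi_i,\dots,D_i^k\varphi_i)_i$ of the space of $k$-jets, it is $\partial/\partial\varphi_i$.

We say that $Q=\sum_i(c_i\xi_i+e_iD_i)$, with $c,e\in F'^{\,n}$, is \emph{tangent} if $QP=0$ in $F'$ for all $P\in\p$. It then defines a derivation of $F$ into $F'$ and, by the chain rule, a derivation of $F'$.

The next lemma is the heart of the proof. It plays the part of the Gauss map argument in the theorem of Bloch and Ochiai \cite{Och}. The passage from a rank condition to an inequality of heights, by way of Siu's criterion, is modelled on \cite{DGH}.

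\begin{lemma}\label{tangent}
For almost every $\sigma\in\Sigma$, there is $c\in F'^{\,n}\setminus\{0\}$ such that $\sum c_i\xi_i$ is tangent.
\end{lemma}

\begin{proof}
The vectors $c$ for which $\sum c_i\xi_i$ is tangent to $W_k$ form a subspace of $F'^{\,n}$ which decreases with $k$. So it is enough to show, for fixed $k$, that this subspace is almost surely non-zero. Suppose not, and let $s=\dim W_k$. On a set of $\sigma$ of positive measure, the functions
\[
x_i,\qquad D_i^j\varphi_i\quad(1\leq j\leq k)
\]
then have generic rank $s$ on $W_k$. Shrinking this set, we select $s$ of them, with indices independent of $\sigma$, whose Jacobian is not identically zero. Replace each selected $D_i^j\varphi_i$ by $d^jz_{i,N}/dx_i^j$, and keep each selected $x_i$. We obtain elements $h_1,\dots,h_s$ of $K_k^N$.

Let $W^N$ be a smooth projective model of $K_k^N$ on which the finitely many functions used below are morphisms to $\PP^1$. Write $[h]$ for the nef class of the polar divisor of $h$, and put $H=[h_1]+\dots+[h_s]$. In what follows, constants $C$ do not depend on $N$.

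\smallskip
\emph{A lower bound for $H^s$.} An embedding $\sigma$ sends $d^jz_{i,N}/dx_i^j$ to $D_i^j(g_{i,N}(Y_{i,0}))$. By Lemma~\ref{charts}, the quotient of this germ by the constant $g_{i,N}'(y_i^0)$ converges to $D_i^j\varphi_i$, and this constant has modulus $e^{O(N)}$.

Let $\mathrm{vol}$ be the Haar measure of $(\CC^*)^s$, which is insensitive to such constants. By countable additivity, there are a ball $O\subset W_k$ near $w_k$ and a set $\Sigma'\subset\Sigma$ of positive measure with the following property. For all large $N$ and all $\sigma\in\Sigma'$, the map $\sigma(h)=(\sigma(h_1),\dots,\sigma(h_s))$ sends $O$ into
\[
\{u\in(\CC^*)^s:\ \bigl|\log|u_a|\bigr|\leq CN\text{ for all }a\},\qquad\text{and}\qquad\int_O\sigma(h)^*\mathrm{vol}\geq1/C .
\]
The target set has volume at most $CN^s$. The elements of $\Sigma'$ define at least $m_N/C$ distinct sheets of $W^N$ above $O$. So $h:W^N\to(\PP^1)^s$ has degree at least $m_N/(CN^s)$, and
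\begin{equation}\label{lower}
H^s\geq m_N/(CN^s).
\end{equation}

\smallskip
\emph{An upper bound for $H^{s-1}\cdot[y_i]$.} Let $A$ be the sum of the classes $[x_i]$ and $[y_{i,j}]$, $j\leq k$. It comes from a fixed model of $K_k$, so $A^s\leq Cm_N$.

Write $S=R_i^{\circ N}$ and $z=z_{i,N}$, so that $S(z)=y_i$ and $d_i^N[z]=[y_i]$. By implicit differentiation, $d^jz/dx_i^j$ is a polynomial, independent of $N$, in $1/S'(z)$, the $S^{(a)}(z)$ and the $y_{i,a}$, with $1\leq a\leq j$. The rational function $S^{(a)}$ has degree at most $(a+1)d_i^N$. Hence $CA-H$ is an effective $\QQ$-class for a suitable integer $C$. Intersection numbers of nef classes are monotone, so
\begin{equation}\label{upper}
H^{s-1}\cdot[y_i]\leq Cm_N .
\end{equation}

Siu's criterion \cite[Theorem 2.2.15]{Laz} says that if $L,L'$ are nef and $L^s>sL^{s-1}\cdot L'$, then $L-L'$ is big. By \eqref{lower} and \eqref{upper}, there is an integer $C_0$ such that for all large $N$ and all $i$
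\begin{equation}\label{big}
\text{a positive multiple of }\ C_0N^sH-[y_i]\ \text{ is effective.}
\end{equation}
We now fix such an $N$ with $ns(k+1)C_0N^s2^{-N}<1$.

\smallskip
\emph{Characteristic functions.} The elements of $K_k^N$ are meromorphic functions on $U$. This gives a holomorphic map $U\to W^N$ with Zariski dense image. Choose $t_1\in U$ outside the poles of the functions considered and outside the effective divisors provided by \eqref{big}.

For large generic $\tau$, let $U_\tau$ be the component of $\{\|x\|<\tau\}$ containing $t_1$. It is relatively compact, because $U\to\CC^n$ is proper. Let $G_\tau$ be its Green function with pole $t_1$, and $\varpi_\tau$ the harmonic measure seen from $t_1$. Let $\omega$ be the spherical area form of mass one. For $f$ meromorphic on $U$ and finite at $t_1$, the Green--Jensen formula gives
\[
T(f):=\int_{U_\tau}G_\tau\,f^*\omega=\int\log^+|f|\,d\varpi_\tau+\sum_{f(t)=\infty}G_\tau(t)+O(1).
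\]
Here and below, $O(1)$ and $o(\cdot)$ refer to $\tau\to\infty$. The same formula shows that $\int G_\tau\,dd^cu=O(1)$ for bounded smooth $u$. Applied to the logarithm of the norm of a section given by \eqref{big}, it yields the first main theorem:
\begin{equation}\label{height}
T(y_i)\leq C_0N^s\sum_aT(h_a)+O(1).
\end{equation}

Put $T=\sum_iT(y_i)$. The measure $\Psi_i^*\omega$ has infinite mass. For every $M>0$ it therefore dominates a compactly supported smooth measure of mass $M$, which is of the form $M\omega+dd^cu$ with $u$ smooth on $\PP^1$. Hence $T(y_i)\geq M\,T(x_i)-O(1)$. Moreover $\sum_iT(x_i)\geq\log\tau-O(1)$, since $\|x\|=\tau$ on $\partial U_\tau$. It follows that
\[
T\to\infty\qquad\text{and}\qquad T(x_i)=o(T).
\]
From $R_i^{\circ N}(z_{i,N})=y_i$ we get $T(z_{i,N})=d_i^{-N}T(y_i)+O(1)$. The pointwise inequality \eqref{cauchy} controls both the boundary term and the poles of the derivatives, so
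\[
T\bigl(d^jz_{i,N}/dx_i^j\bigr)\leq(j+1)\,T(z_{i,N})+O(T(x_i))+O(1).
\]
Thus $T(h_a)\leq(k+1)2^{-N}T+o(T)$ for every $a$. Summing \eqref{height} over $i$ gives
\[
T\leq ns(k+1)C_0N^s2^{-N}\,T+o(T),
\]
contrary to the choice of $N$.
\end{proof}

From now on we fix one $\sigma$ for which the conclusions of Lemma~\ref{charts}, Proposition~\ref{hyper} and Lemma~\ref{tangent} hold. The rest of the proof is algebraic.

Let $\Omega'=F'\otimes_F\Omega_F$ be the space of germs of meromorphic $1$-forms on the $(W_k,w_k)$. It is a module over the ring $F'[D]$ of differential operators, with $D$ acting by $L_D$. The $\theta_{i,j}$ are linearly dependent. By the minimality of $n$, omitting one of the $x_i$ gives a free configuration. Therefore
\begin{equation}\label{support}
\text{every non-trivial relation between the $\theta_{i,j}$ in $\Omega'$ involves every index $i$.}
\end{equation}

\begin{lemma}\label{constants}
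In Lemma~\ref{tangent} one can choose $c$ so that $Dc_i=0$ for all $i$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the space of $c\in F'^{\,n}$ such that $Q=\sum(c_i\xi_i+e_iD_i)$ is tangent for some $e$. It is non-zero by Lemma~\ref{tangent}. Evaluating on the $x_i$ and the $y_{i,j}$, we find
\[
[D,Q]=\sum_i\bigl((Dc_i)\,\xi_i+(De_i-Q\rho_i)\,D_i\bigr).
\]
So $\mathcal C$ is stable under $D$, and its reduced echelon basis is killed by $D$. Take $c$ in this basis and a corresponding $Q$. Subtracting a multiple of $D$, we may assume $e_1=0$. Then $[D,Q]$ is a tangent combination of the $D_i$ which kills $x_1$. By Lemma~\ref{curve}, $[D,Q]=0$. We show that $e=0$.

Put $p_i=D_i\varphi_i$ and $\vartheta_i=d\varphi_i-p_i\,dx_i=\theta_{i,0}/v_i$. We have $Qx_i=e_i$, $Q\varphi_i=c_i+e_ip_i$ and $Qp_i=e_iD_ip_i$. Hence
\[
L_Q\vartheta_i=dc_i+e_i\bigl(dp_i-(D_ip_i)\,dx_i\bigr)=dc_i+\kappa_i\,D\vartheta_i,\qquad\kappa_i=e_i/\rho_i .
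\]

By \eqref{lie}, relations between the $\theta_{i,j}$ are the same thing as relations $\sum A_i\vartheta_i=0$ with $A_i\in F'[D]$. By \eqref{support}, the map $(A_i)\mapsto A_1$ embeds the module of these relations into $F'[D]$, whose left ideals are principal. Let $(A_i)$ be a generator. All the $A_i$ are non-zero.

Apply $L_Q$, which commutes with $L_D$, and let $A_i^Q$ be the operator obtained by applying $Q$ to the coefficients of $A_i$. We get
\[
\sum_i\bigl(A_i^Q+A_i\kappa_iD\bigr)\vartheta_i=-\sum_iA_i\,dc_i .
\]
Since $L_D\,dc_i=0$, the right-hand side lies in a finite-dimensional space stable under $D$. It is therefore killed by a monic operator $B$. So there is an operator $B'$ such that
\[
B\,\bigl(A_i^Q+A_i\kappa_iD\bigr)=B'A_i\qquad\text{for all }i .
\]
Then $\ord B'\leq\ord B+1$. Comparing the terms of order $\ord B+\ord A_i+1$, we see that $\kappa_i$ is the coefficient of $D^{\ord B+1}$ in $B'$. So $\kappa_i$ does not depend on $i$. As $\kappa_1=0$, we get $e=0$.
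\end{proof}

\begin{proof}[End of the proof of the main theorem]
Let $Q=\sum c_i\xi_i$ be given by Lemma~\ref{constants}, and let $I=\{i:c_i\neq0\}$. We have $Q\varphi_i=c_i$.

Suppose first that $y_i,y_j$ are algebraically dependent for two distinct indices $i,j\in I$. Then $d\varphi_j=f(y_i)\,d\varphi_i$ for some germ $f$ of one variable. Evaluating on $Q$ gives $f(y_i)=c_j/c_i$, which is killed by $D$. Since $Dy_i\neq0$, the germ $f$ is constant. So $\varphi_j$ is an affine function of $\varphi_i$. By Lemma~\ref{charts}(ii), all the germs $\sigma(z_{i,N})$ and $\sigma(z_{j,M})$ are then meromorphic functions on $\CC$ of the single variable $\varphi_i$. By Picard's theorem, every field $\CC(z_{i,N},z_{j,M})$ has genus at most $1$. By Proposition~\ref{genus} the pair is special, which is excluded.

So the $y_i$, $i\in I$, are pairwise algebraically independent. By Proposition~\ref{hyper} and Lemma~\ref{abel}, the germs $v_i^{(j)}(y_i)$ with $i\in I$ are algebraically independent over $F$. The same holds for the $q_{i,j}$, $i\in I$, because $q_{i,j}$ is $y_{i,1}^j\,v_i^{(j)}(y_i)$ plus an $F$-linear combination of lower derivatives.

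Take a non-trivial relation over $F$ between the $\theta_{i,j}$, together with its Lie derivatives along $D$:
\[
\sum_{i,j}a^{(r)}_{i,j}\,\theta_{i,j}=0,\qquad 0\leq r<\#I,\quad a^{(r)}_{i,j}\in F .
\]
Evaluating on $Q$, we obtain
\[
\sum_{i\in I}c_i\,\ell_{r,i}=0,\qquad\text{where}\quad\ell_{r,i}=\sum_ja_{i,j}^{(r)}q_{i,j}.
\]
By \eqref{support} and \eqref{lie}, for fixed $i$ the $\ell_{r,i}$ are non-zero linear forms in the $q_{i,j}$, of distinct orders. Different indices $i$ involve different variables. So the entries of the square matrix $(\ell_{r,i})$ are algebraically independent over $F$, and its determinant is not zero. Hence $c=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of the corollary]
(a) The $x_i$ generate a field of transcendence degree one. By the main theorem, the $\Psi_i^{(j)}(x_i)$ are algebraically independent over it. The derivatives with respect to $t$ are obtained from them by a triangular linear change. In the three examples, take $x_i=t+i$, $t^{p^i}$ or $q^it$. No pair is special, by Proposition~\ref{special}.

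(b) Let $x_1(y),\dots,x_n(y)$ be the branches. A special pair would give $\Psi(cx)=\Psi(x)$ with $c\neq1$, which is impossible near $0$. The field $K_k$ is generated by the $n(k+1)+1$ elements $y$ and $x_i^{(j)}(y)$, $j\leq k$. By the main theorem they are independent.

(c) Let $u\circ R_1=R_2\circ u$ near the fixed point $\Psi_1(0)$. The germ $u\circ\Psi_1$ extends to a linearizer $\Psi_2$ of $R_2$. If $u$ is not algebraic, the pair $x_1=x_2=t$ is not special. By (a), all the derivatives of $\Psi_1$ and $\Psi_2$ are algebraically independent. The chain rule then shows that the $u^{(j)}(\Psi_1)$ are independent over $\CC(\Psi_1)$.
\end{proof}

\section{Remarks}

1 - Integrable maps can be added to the statement. Let $(x_i)$ have no special pair. Let $G$ be a semi-abelian variety of dimension $g$, and let $u:U\to\operatorname{Lie}G$ be a holomorphic map such that $\exp u$ lies in no translate of a proper algebraic subgroup. Then
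\[
\trdeg_\CC K_k(u,\exp u)\geq n(k+1)+g+\rk(x,u).
\]
Indeed, Ax's proof \cite{Ax2,Kir} shows that the $g$ K\"ahler differentials which express the equation of $\exp$ are linearly independent. They vanish on $U$ and are killed by $L_D$, for $D$ as in the proof of Lemma~\ref{free}. We have proved that the $\theta_{i,j}$ are independent, so by \eqref{lie} their span has no non-zero finite-dimensional subspace stable under $L_D$. The two families are therefore jointly independent, and one concludes as in Lemma~\ref{free}. This covers the linearizers of all rational maps of degree at least two at once.

2 - The proof of Lemma~\ref{tangent} uses that $\Psi$ is defined on the whole plane. It does not apply as it stands to B\"ottcher coordinates or to linearizing coordinates at attracting points, which have natural boundaries in general. We do not know whether the main theorem holds for them.

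3 - An endomorphism of $\PP^m$ has entire Poincar\'e maps $\CC^m\to\PP^m$, and its generic backward orbits carry polynomial normal forms instead of affine charts. It is natural to expect an analogue of Lemma~\ref{tangent} in this setting. The obstructions would then have to include the invariant fibrations of each map, in addition to relations between pairs.

\end{document}
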